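# Explicit reduction to depth zero for characters of tame $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spice expressed the character of a tame supercuspidal representation in terms of the depth-0 character in its Yu datum, under hypotheses that are verified for general groups only in characteristic 0 and large residual characteristic $p$. We prove such a formula, at all compact elements, for every irreducible smooth representation of a tame reductive group. The local field may have any characteristic, and $p$ need only be odd and prime to the order of the Weyl group.

## 1. Introduction

### 1.1. Motivation

Yu's construction [Yu] builds a supercuspidal representation $\pi$ of $G$ from a tower $G^0\subseteq\dots\subseteq G^\ell=G$ of twisted Levi subgroups, characters $\phi_j$ of the $G^j$, and a depth-0 representation $\sigma$ of $G^0$. Continuing [AS, S1], Spice showed in [S2, §10.2] how to convert an expansion of the character of $\sigma$ in Fourier transforms of orbital integrals into one for $\pi$. That theorem underlies the endoscopic character identities of [FKS]. The signs that occur in it have recently been explained by Fintzen and Kaletha [FK].

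Spice's theorem has three restrictions. First, $\pi$ must be supercuspidal. Second, it assumes the homogeneity theorem of [KM1], a mock exponential map, and the convergence of orbital integrals. The general sufficient conditions in [S2, §5.2] require characteristic 0, convergence of the exponential map, and $p+1\ge\max\{272,6\operatorname{rk}G\}$. Third, each $\phi_j$ must become an additive character in mock-exponential coordinates. In characteristic $p$ this can fail however large $p$ is, since additive characters have order dividing $p$ and $\phi_j$ need not.

Less is known for other representations. Kim and Murnaghan [KM2] proved that expansions about the identity exist. For $\mathrm{GL}_n$, the coefficients have been compared with those for smaller groups through Hecke algebras [Mu, CK]. For general tame groups, the category of representations has been reduced to depth 0 by Adler, Fintzen, Mishra and Ohara [AFMO] and by Dat and Fintzen [DF]. We know of no character formula accompanying either reduction.

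We remove all three restrictions. In place of a correspondence between orbital integrals, we use a linear operator $I$ on invariant generalised functions: take a Fourier transform, spread out by conjugation, and transform back. For $\ell=1$, our formula near an absolutely semisimple element $\gamma$ with connected centraliser $J$ reads
$$\Theta_\pi(\gamma\,\cdot)=\sum_g\pm\, I_{J\cap g^{-1}G^0g}^{J}\bigl(\Theta_{(\sigma\otimes\phi_0)^g}(\gamma\,\cdot)\bigr).$$
The general statement is Theorem 7.2. By Corollary 7.3 it applies to every irreducible representation. Corollary 7.4 recovers Spice's expansion and extends it beyond the supercuspidal case.

The result has some limits. We centre only at absolutely semisimple elements, which is the case $R_{-1}=0+$ of [S2]. The resulting neighbourhoods cover all compact elements, but we do not re-derive the variants with deeper centres. For supercuspidal representations we reach all elements that are compact modulo the centre, hence the whole support of the character. For other representations the unconditional result concerns compact elements only. Finally, we do not prove new cases of the nilpotent expansion of depth-0 characters.

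### 1.2. Structure of the paper

After fixing notation in §2, we construct a substitute for the logarithm in §3 and study neighbourhoods of generic elements in §4. In §5 we prove Theorem 5.1, which replaces homogeneity, and use it to define $I$. In §6 we say what it means for $\pi$ and $\sigma$ to match, and exhibit matching pairs. The induction along the tower is carried out in §7.

### 1.3. Acknowledgements

The strategy of comparing characters by sampling them against characters of compact, open subgroups comes from [KM1, S1, S2]. Identity (5.2) is a variant of the last theorem of [S2, §7.2], and Lemma 6.3(b) is a variant of a result in [S2, §8.2]. The proof of Theorem 5.1 is modelled on DeBacker's descent and recovery [D]. Improving a degenerate coset by moving in the building goes back to [MP]; see also [BS]. Quasi-logarithms come from [KV, BKV]. Lemma 4.1 collects facts that are essentially in [Yu, KM1, F1], and Lemma 6.1 is Yu's intertwining argument. The existence of matching pairs in general is due to Dat and Fintzen.

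## 2. Notation

Let $F$ be a non-Archimedean local field with residual characteristic $p$ and valuation $\operatorname{ord}$ onto $\mathbb Z$. Fix a character $\Lambda$ of $F$ that is trivial on the maximal ideal but not on the ring of integers. Let $\mathbf G$ be a connected, reductive $F$-group with absolute Weyl group $W$.

*Throughout the paper, $\mathbf G$ splits over a tame extension, and $p$ is odd and does not divide $|W|$.*

A *centraliser subgroup* is a group $\mathbf H=C_{\mathbf G}(\mathbf D)^\circ$, where $\mathbf D$ is a smooth $F$-subgroup of a maximal torus. Such groups satisfy the same assumption, and their twisted Levi subgroups are again centraliser subgroups. We write $H=\mathbf H(F)$ and $\mathfrak h=\operatorname{Lie}(\mathbf H)(F)$.

We let $\mathcal B(G)$ denote *either* the enlarged *or* the reduced building; the arguments are the same for both. Write $\mathcal B(H)$ for the image in it of the enlarged building of $H$, and $H_x$ for the stabiliser of $x$. An element is *bounded* if it fixes a point of $\mathcal B(G)$. This means compact in the first case, and compact modulo the centre in the second.

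The Moy–Prasad filtrations are $H_{x,a}$ and $\mathfrak h_{x,a}$, and their unions over $x\in\mathcal B(H)$ are $H_a$ and $\mathfrak h_a$. We write $d(X)=\sup\{a:X\in\mathfrak h_a\}$. We use the following standard facts; a general reference for buildings is [KP].

**(F1)** Maximal tori of $\mathbf H$ split over tame extensions [F1], and form finitely many $H$-conjugacy classes. The filtrations (in positive depth, for groups) are compatible with tame base change and with the inclusion $\mathbf H\subseteq\mathbf G$.

**(F2)** There is a non-degenerate, invariant, symmetric form $\langle\ ,\ \rangle$ on $\mathfrak g$ that identifies the filtrations of $\mathfrak g$ and $\mathfrak g^*$ [AR, Proposition 4.1]. If $\mathfrak k^\bullet$ denotes the dual in $\mathfrak h$ of a lattice $\mathfrak k$ under $\Lambda\langle\ ,\ \rangle$, then $\mathfrak h_{x,a}^\bullet=\mathfrak h_{x,(-a)+}$. Non-degenerate subspaces of $\mathfrak g$ carry their self-dual measures.

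**(F3)** The semisimple part $X_{ss}$ of $X\in\mathfrak h$ is rational [Mc, Proposition 48]. If $\mathbf S$ is a maximal torus with $X_{ss}\in\mathfrak s$, then $d(X)$ is the depth of $X_{ss}$ in $\mathfrak s$, and so does not depend on $\mathbf H$. The sets $\mathfrak h_a$ and $\mathfrak h_{a+}$ are open and closed. See [AD, §3] and (F1).

**(F4)** Let $k$ be a field of characteristic $0$ or $p$. The roots that vanish on an element of $X_*(\mathbf S)\otimes k$ form a Levi subsystem, whose Weyl group is the stabiliser of that element. The centraliser in $\mathbf H$ of a semisimple element of $\mathfrak h$ is a twisted Levi subgroup. See [St].

**(F5)** The group $H$ acts cocompactly on $\mathcal B(H)$. Fix $x$ and $a$. For $y$ near $x$ and $\delta>0$ small, we have $H_y\subseteq H_x$ and
$$\mathfrak h_{x,a+}\subseteq\mathfrak h_{y,a+\delta}\subseteq\mathfrak h_{y,a}\subseteq\mathfrak h_{x,a},$$
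and similarly for groups. The depth of $X$ at $y$ is continuous in $y$ and concave along geodesics.

Suppose that $X\in\mathfrak h_{x,-a}$ and $d(X)>-a$. By (F5), there are $y$ arbitrarily near $x$ with $X+\mathfrak h_{x,(-a)+}\subseteq\mathfrak h_{y,(-a)+}$. Thus the elements of a coset $X+\mathfrak h_{x,(-a)+}$ in $\mathfrak h_{x,-a}$ either all have depth greater than $-a$, or all have depth $-a$. We call the coset *degenerate* or *non-degenerate* accordingly.

**(F6)** If $u\in H_x$ is topologically unipotent, meaning that $u^{p^n}\to1$, then $u\in H_{y,0+}$ for points $y$ arbitrarily near $x$. Indeed, $\pi_1(\mathbf H)$ has no $p$-torsion and inertia acts on it through a group of order prime to $p$. So the Kottwitz homomorphism kills $u$, and $u\in H_{x,0}$. Its image in the reductive quotient lies in the unipotent radical of a rational Borel subgroup.

Let $\mathbf H'$ be a twisted Levi subgroup of $\mathbf H$, with orthogonal decomposition $\mathfrak h=\mathfrak h'\oplus\mathfrak h^\perp$. For $x\in\mathcal B(H')$ and $0<t\le b\le 2t$, let $(H',H)_{x,(b,t)}$ be Yu's group, with associated lattice $\mathfrak h'_{x,b}\oplus\mathfrak h^\perp_{x,t}$. When $r>0$ is given, put $s=r/2$ and
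$$Q_x=(H',H)_{x,(r,s)},\qquad L_x=(H',H)_{x,(r,s+)},\qquad M_x=(H',H)_{x,(r+,s+)},$$
with lattices $\mathfrak q_x$, $\mathfrak l_x$, $\mathfrak m_x$. These groups are normalised by $H'_xQ_x$. We have $L_x=H'_{x,r}M_x$, and the usual commutator relations give
$$[Q_x,\;H'_{x,0+}L_x]\subseteq M_x.\tag{2.1}$$

We write $\operatorname{Av}_{k\in K}$ for the mean over a compact group $K$, and $V^{(K,\theta)}$ for the subspace of $V$ on which $K$ acts by the character $\theta$.

## 3. Logarithms

**Definition 3.1.** A *logarithm* is a $G$-equivariant map $\lambda:G_{0+}\to\mathfrak g_{0+}$ with the following properties, for every centraliser subgroup $\mathbf H$, every $x\in\mathcal B(H)$, and all $a,r>0$.

- **(L1)** It carries $H_{x,a}$ into $\mathfrak h_{x,a}$ and induces the Moy–Prasad isomorphism $H_{x,a}/H_{x,2a}\to\mathfrak h_{x,a}/\mathfrak h_{x,2a}$.
- **(L2)** $\lambda(uk)\in\lambda(u)+\lambda(k)+\mathfrak h_{x,a+}$ for $u\in H_{x,0+}$ and $k\in H_{x,a}$.
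- **(L3)** $\lambda(uM_x)\subseteq\lambda(u)+\mathfrak m_x$ for every twisted Levi subgroup $\mathbf H'$ with $x\in\mathcal B(H')$ and every $u\in H'_{x,0+}$.

**Proposition 3.2.** *A logarithm exists.*

*Proof.* Let $E/F$ be a finite, tame, Galois splitting field. We first find an equivariant morphism $\lambda_1:\mathbf G_E\to\operatorname{Lie}(\mathbf G_E)$, with $\lambda_1(1)=0$ and differential the identity at $1$, that extends to a Chevalley model over $\mathcal O_E$.

The isogeny $\mathbf G\to\mathbf G_{\rm ad}\times\mathbf G/\mathbf G_{\rm der}$ is étale over $\mathcal O_E$, so it suffices to treat $\mathrm{GL}_1$ and simple adjoint groups. For $\mathrm{GL}_1$, use $t\mapsto t-1$. A simple adjoint group has a representation $\rho$ with unimodular trace form: the standard one in type $B$, its tensor square in types $C$ and $D$, and the adjoint one otherwise. Project $\rho(g)-1$ orthogonally onto the Lie algebra.

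All Chevalley models are conjugate under $\mathbf G_{\rm ad}(E)$, so $\lambda_1$ and its Galois conjugates extend to each of them. Choose $c\in\mathcal O_E$ of trace $1$. Then $\lambda=\sum_{\tau\in\operatorname{Gal}(E/F)}\tau(c\lambda_1)$ has the same properties and is defined over $F$. By equivariance, it carries each centraliser subgroup into its Lie algebra.

Let $\mathbf S$ be a maximal torus of $\mathbf H$ (of $\mathbf H'$, for (L3)) whose apartment over a tame splitting field contains $x$. Over that field, elements of the groups in Definition 3.1 are products of root elements $k_i=u_{\alpha_i}(t_i)$ and elements $k_i=\mu_i(1+t_i)$ with $\mu_i\in X_*(\mathbf S)$. In the second case put $\alpha_i=0$. Let $d_i>0$ be the depth of $k_i$ at $x$. We have
$$\lambda(k_1\cdots k_n)=\sum_m t^mY_m,$$
where $Y_m$ is integral and has $\mathbf S$-weight $\sum m_i\alpha_i$. Hence $t^mY_m$ has depth at least $\sum m_id_i$ at $x$.

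The linear terms give the Moy–Prasad isomorphism, so (L1) and (L2) follow. For (L3), consider a monomial involving a variable from $M_x$. It has depth greater than $r$, unless it has degree one in those variables and that variable belongs to a root outside $\mathbf H'$. In that case it has depth greater than $s$, and its weight is non-trivial on $Z(\mathbf H')^\circ$, so it is orthogonal to $\mathfrak h'$. ∎

**Remark 3.3.** In characteristic 0, with $p$ large, the usual $\log$ is a logarithm. Let $\rho$ be a closed embedding of the Chevalley model in $\mathrm{GL}_N$, let $e$ bound the ramification degrees of the splitting fields of maximal tori, and suppose that $p\ge 3Ne\operatorname{ord}(p)+2$.

The proof above needs only that a monomial of degree at least 2 has depth at least $d_i+d_{i'}$ for any two of its variables, counted with multiplicity. A product of $Ne$ operators of positive depth has depth at least 1. In a term of $(\rho(g)-1)^n/n$ with $n\ge2$, the factors not containing the two chosen variables form at most three runs. They contribute depth at least $\lfloor (n-2)/(3Ne)\rfloor\ge\operatorname{ord}(n)$, which absorbs the denominator.

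For the rest of the paper, fix a logarithm $\lambda$, and put $\psi_X(k)=\Lambda\langle X,\lambda(k)\rangle$. By (L1),
$$\operatorname{Ad}(k)X\in X+[\lambda(k),X]+\mathfrak h_{x,c+2t}\qquad(k\in H_{x,t},\ X\in\mathfrak h_{x,c},\ t>0).\tag{3.1}$$

**Lemma 3.4.** *The map $\lambda:H_{0+}\to\mathfrak h_{0+}$ is a homeomorphism that matches Haar measures. Let $(K,\mathfrak k,X,u)$ be either*

- *$(H_{x,a},\mathfrak h_{x,a},X,u)$ with $X\in\mathfrak h_{x,-a}$ and $u\in H_{x,0+}$, or*
- *$(L_x,\mathfrak l_x,X,u)$ with $X\in\mathfrak h'_{x,-r}$ and $u\in H'_{x,0+}$.*

*Then $\lambda(uK)=\lambda(u)+\mathfrak k$, and $\psi_X(uk)=\psi_X(u)\psi_X(k)$ for $k\in K$.*

*Proof.* By (L1), (L2) and induction on the jumps of the filtration, $\lambda$ induces bijections $H_{x,0+}/H_{x,a}\to\mathfrak h_{x,0+}/\mathfrak h_{x,a}$. So it is a homeomorphism $H_{x,0+}\to\mathfrak h_{x,0+}$ that matches Haar measures. By (F5), the ratio of the measures is locally constant in $x$, hence constant.

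If $Y\in\mathfrak h_{x,0+}\cap\mathfrak h_{y,0+}$, then $Y$ has a unique preimage in $H_{z,0+}$ for each $z\in[x,y]$. This preimage is locally constant in $z$, so $\lambda$ is injective. Comparing measures shows that (L3) is an equality, and the rest follows from (L2) and $L_x=H'_{x,r}M_x$. ∎

We normalise the Haar measure on $H$ so that $\lambda$ preserves measure. For two pairs $(K_i,\psi_{X_i})$ as in the lemma, or conjugates of them, injectivity gives $\lambda(K_1\cap K_2)=\mathfrak k_1\cap\mathfrak k_2$. Hence
$$\psi_{X_1}=\psi_{X_2}\text{ on }K_1\cap K_2\quad\Longrightarrow\quad(X_1+\mathfrak k_1^\bullet)\cap(X_2+\mathfrak k_2^\bullet)\ne\emptyset.\tag{3.2}$$

## 4. Generic elements

Throughout §§4 and 5, $\mathbf H$ is a centraliser subgroup. Let $r>0$. A semisimple $\Gamma\in\mathfrak h$ is *generic of depth $-r$* if $d(\Gamma)=-r$ and every non-zero root value $d\alpha(\Gamma)$ has valuation $-r$. We then put
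$$\mathbf H'=C_{\mathbf H}(\Gamma),\qquad\mathcal U=\Gamma+\mathfrak h'_{(-r)+},\qquad\mathcal V=\operatorname{Ad}(H)\,\mathcal U,$$
and $D_{H/H'}(\Gamma)=\det(\operatorname{ad}\Gamma\mid\mathfrak h^\perp)$. If $x\in\mathcal B(H')$ and $X\in\mathcal U\cap\mathfrak h'_{x,-r}$, then $X+\mathfrak h'_{x,(-r)+}\subseteq\mathcal U$, because the coset of $X-\Gamma$ is degenerate.

**Lemma 4.1.**

(a) *As $\Gamma$ varies, the sets $\mathcal U$ partition $\{X\in\mathfrak h:d(X)=-r\}$. If $h\in H$ and $\operatorname{Ad}(h)\mathcal U$ meets $\mathcal U$, then $h\in H'$.*

(b) *Let $x\in\mathcal B(H')$ and $X\in\mathcal U\cap\mathfrak h'_{x,-r}$. Then $\operatorname{ad}X:\mathfrak h^\perp_{x,t}\to\mathfrak h^\perp_{x,t-r}$ is bijective for all $t$. For $0<t\le b\le2t$,*
$$\operatorname{Ad}\bigl((H',H)_{x,(b,t)}\bigr)(X+\mathfrak h'_{x,b-r})=X+\mathfrak h'_{x,b-r}+\mathfrak h^\perp_{x,t-r}.$$

(c) *If $x\in\mathcal B(H)$ and $X\in\mathcal U\cap\mathfrak h_{x,-r}$, then $x\in\mathcal B(H')$, and*
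$$X+\mathfrak h_{x,(-r)+}=\operatorname{Ad}(H_{x,0+})(X+\mathfrak h'_{x,(-r)+})\subseteq\mathcal V.$$

(d) *The set $\mathcal V$ is open and closed, and $H\times^{H'}\mathcal U\to\mathcal V$ is a homeomorphism.*

*Proof.* (a) Suppose that $d(X)=-r$ and $X_{ss}\in\mathfrak s$. Put $\Phi_X=\{\alpha:\operatorname{ord}d\alpha(X_{ss})>-r\}$, a Galois-stable Levi subsystem by (F4). The average of $X_{ss}$ over the Weyl group of $\Phi_X$ is rational, is congruent to $X_{ss}$ modulo $\mathfrak s_{(-r)+}$, and is killed by $\Phi_X$. It is therefore generic, and its set $\mathcal U$ contains $X$.

Conversely, let $X\in\mathcal U$, and choose $\mathbf S\subseteq\mathbf H'$ with $X_{ss}\in\mathfrak s$. Then $X_{ss}\in\Gamma+\mathfrak s_{(-r)+}$, so $d(X)=-r$ and the root system of $\mathbf H'$ is $\Phi_X$. In particular $C_{\mathbf H}(X_{ss})\subseteq\mathbf H'$, so this applies to every $\mathbf S$ with $X_{ss}\in\mathfrak s$. Thus $X$ determines $\mathbf H'$, and determines $\Gamma$ up to a central element of $\mathfrak h'$ of depth greater than $-r$. Hence it determines $\mathcal U$.

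If $\operatorname{Ad}(h)\mathcal U$ meets $\mathcal U$, it follows that $h$ normalises $\mathbf H'$ and fixes $\Gamma$ up to such an element. Over a separable closure, $h\mathbf H'$ then contains an element that normalises $\mathbf S$ and fixes the reduction of $\Gamma$. By (F4), that element lies in $\mathbf H'$.

(b) The first claim is clear for $X=\Gamma$. The operator $A=(\operatorname{ad}\Gamma)^{-1}\operatorname{ad}(X-\Gamma)$ on $\mathfrak h^\perp$ preserves the filtration at $x$. It strictly raises the filtration at any $z$ with $X-\Gamma\in\mathfrak h'_{z,(-r)+}$. So $\sum(-A)^n$ converges to an inverse of $1+A$ that preserves the filtration at $x$.

By (3.1), the right side of the displayed equality is stable under the group. Suppose that one of its elements has $\mathfrak h^\perp$-component $Z\in\mathfrak h^\perp_{x,t'-r}$, with $t'\ge t$. Choose $k$ with $\lambda(k)\in\mathfrak h^\perp_{x,t'}$ and $[\lambda(k),X]=-Z$. Conjugation by $k$ moves the component into $\mathfrak h^\perp_{x,t'+t-r}$. Iterate and pass to the limit.

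(c) For the first claim we may pass to a tame extension, so that $\mathbf H'\mathbf N$ is a parabolic subgroup with unipotent radical $\mathbf N$. Write $x=n^{-1}z$ with $n\in N$ and $z\in\mathcal B(H')$. Then $\operatorname{Ad}(n)X\in(X+\mathfrak n)\cap\mathfrak h_{z,-r}$, so $X\in\mathfrak h'_{z,-r}$.

Grade $\mathfrak n$ by a central cocharacter of $\mathbf H'$ defining the parabolic subgroup. If $n\in N_{\ge i}$ has image $Y\in\mathfrak n_i$, then the degree-$i$ part of $\operatorname{Ad}(n)X$ is $[Y,X]$. By (b), $Y\in\mathfrak h_{z,0}$. Left multiplication by an element of $N\cap H_{z,0}$ therefore moves $n$ into $N_{\ge i+1}$ without changing $x$. Eventually $n=1$ and $x=z$. The second claim is (b) with $b=t$ small.

(d) The map is bijective by (a), and $H\times\mathcal U\to\mathfrak h$ is submersive by (b). The closed set $\{d=-r\}$ is a disjoint union of open sets $\mathcal V$, so each of them is closed. ∎

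The next lemma does the work for which $\mathfrak{sl}_2$-triples are used in [D].

**Lemma 4.2.** *Let $a>0$ and $X\in\mathfrak h_{x,-a}$. Suppose that $u\in H_x$ is topologically unipotent and fixes the coset $X+\mathfrak h_{x,(-a)+}$. Then there are $y\in\mathcal B(H)$ arbitrarily near $x$ with $u\in H_{y,0+}$ and $X\in\mathfrak h_{y,-a}$. If the coset is degenerate, we can arrange that $X\in\mathfrak h_{y,(-a)+}$.*

*Proof.* Suppose that the coset is degenerate. Let $C$ be the set of $y$ in a small open ball about $x$ with $X\in\mathfrak h_{y,(-a)+}$. By (F5), $C$ is open, convex and non-empty. It depends only on the coset, so it is $u$-stable. A $u$-orbit in $C$ is finite, and by (F5) its closed convex hull lies in $C$. Its circumcentre is thus a fixed point of $u$ in $C$. Apply (F6) at that point.

Otherwise, Lemma 4.1(a, c) gives a generic $\Gamma$ of depth $-a$ with $X\in\mathcal U$ and $x\in\mathcal B(H')$. It also gives $k\in H_{x,0+}$ with $\operatorname{Ad}(ku)X\in X+\mathfrak h'_{x,(-a)+}$. By Lemma 4.1(a), $ku\in H'_x$. This element is topologically unipotent and fixes the degenerate coset of $X-\Gamma$ in $\mathfrak h'$. The first case gives $y\in\mathcal B(H')$ near $x$ with $ku\in H'_{y,0+}$ and $X\in\Gamma+\mathfrak h'_{y,(-a)+}$. Finally, $k\in H_{y,0+}$ by (F5). ∎

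## 5. Invariant generalised functions

### 5.1. A uniqueness theorem

A generalised function is a linear functional on compactly supported, locally constant measures. It therefore has a mean over each non-empty compact, open set. Let $\mathcal D(H)$ be the space of $H$-invariant generalised functions on $H_{0+}$.

A *sample of depth $a>0$* of $T\in\mathcal D(H)$ is a number
$$T\langle u;x,a,X\rangle=\operatorname{Av}_{k\in H_{x,a}}T(uk)\psi_X(k)^{-1},\qquad u\in H_{x,0+},\ X\in\mathfrak h_{x,-a}.$$
It is *non-degenerate* if $d(X)=-a$.

**Theorem 5.1.** *Let $T\in\mathcal D(H)$ and $c>0$. Suppose that all non-degenerate samples of depth at least $c$ vanish, and that all samples $T\langle u;x,c,0\rangle$ vanish. Then $T=0$.*

*Proof.* Let $A(a)$ be the statement that all $T\langle u;x,a,0\rangle$ vanish. It implies $A(a')$ for $a'<a$. Conversely, if $A(a')$ holds for all $a'<a$, then $A(a)$ holds, since $H_{x,a}=H_{x,a'}$ for $a'$ slightly less than $a$. It therefore suffices to show, for $a\ge c$, that $A(a)$ implies $A(a+\delta)$ for some $\delta>0$.

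Assume $A(a)$. We claim that $T$ has mean zero on $uH_{x,a+}$ for every $u\in H_{x,0}\cap H_{0+}$. Note that $uH_{x,0+}\subseteq H_{0+}$, by (F6). The characteristic function of $uH_{x,a+}$ is a combination of the functions
$$f_X(uk)=\psi_X(k)^{-1}\qquad(k\in H_{x,a}),$$
extended by zero, with $X\in\mathfrak h_{x,-a}$. Conjugation by $k\in H_{x,a}$ multiplies $f_X$ by $\psi_X(u^{-1}kuk^{-1})^{\pm1}$. So $T$ kills $f_X$ unless $u$ fixes $X+\mathfrak h_{x,(-a)+}$.

If $u$ does fix it, choose $y$ as in Lemma 4.2. Then $f_X$ is supported in $H_{y,0+}$ and transforms by $\psi_X^{-1}$ under $H_{y,a}\subseteq H_{x,a}$. Its pairing with $T$ is thus a combination of samples $T\langle u';y,a,X\rangle$. If $d(X)=-a$, these vanish by hypothesis. Otherwise $\psi_X$ is trivial on $H_{y,a}$, and they vanish by $A(a)$. This proves the claim.

By (F5), each $x$ has a neighbourhood and a number $\delta_x>0$ such that $H_{y,0+}\subseteq H_{x,0}$ and $H_{x,a+}\subseteq H_{y,a+\delta_x}$ for all $y$ in the neighbourhood. The claim gives $T\langle u;y,a+\delta_x,0\rangle=0$ for those $y$. The $H$-translates of finitely many such neighbourhoods cover $\mathcal B(H)$, and we take the least of their $\delta_x$. ∎

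### 5.2. Transfer from a twisted Levi subgroup

For a distribution $\mu$ on $\mathfrak h$, let $\hat\mu$ be the generalised function $Y\mapsto\int\Lambda\langle\xi,Y\rangle\,d\mu(\xi)$. Since $\mathfrak h_{0+}$ is open and closed, every $T\in\mathcal D(H)$ equals $\hat\mu\circ\lambda$ for some invariant $\mu$. In either case of Lemma 3.4,
$$\operatorname{Av}_{k\in K}T(uk)\psi_X(k)^{-1}=\int_{X+\mathfrak k^\bullet}\Lambda\langle\xi,\lambda(u)\rangle\,d\mu(\xi).\tag{5.1}$$

Let $\Gamma$ be generic of depth $-r$. For an $H'$-invariant distribution $\mu'$ on $\mathfrak h'$, define
$$(i\mu')(f)=|D_{H/H'}(\Gamma)|^{1/2}\int_{H/H'}\int_{\mathcal U}f(\operatorname{Ad}(h)\xi)\,d\mu'(\xi)\,dh\qquad(f\in C_c^\infty(\mathfrak h)).$$
By Lemma 4.1(d), the integrand has compact support in $H\times^{H'}\mathcal U$. Since $H$ and $H'$ are unimodular, Frobenius descent shows that $i$ is a bijection from invariant distributions supported on $\mathcal U$ to invariant distributions supported on $\mathcal V$.

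**Proposition 5.2.**

(a) *There is a well-defined linear map $I_\Gamma:\mathcal D(H')\to\mathcal D(H)$ with $I_\Gamma(\widehat{\mu'}\circ\lambda)=\widehat{i\mu'}\circ\lambda$.*

(b) *Let $\Gamma_1,\dots,\Gamma_n$ be generic of depth $-r$, with the sets $\mathcal V_m$ disjoint. Suppose that the non-degenerate samples of $T\in\mathcal D(H)$ of depth greater than $r$ vanish, and that $T\langle u;x,r,X\rangle=0$ unless $X\in\bigcup\mathcal V_m$. Then $T=\sum_mI_{\Gamma_m}T_m$, where $T_m=\hat\mu_m\circ\lambda$ with $\mu_m$ invariant and supported on $\mathcal U_m$. Moreover, for $\Gamma=\Gamma_m$, $x\in\mathcal B(H')$ and $u\in H'_{x,0+}$,*
$$\operatorname{Av}_{k\in L_x}T(uk)\psi_\Gamma(k)^{-1}=[Q_x:L_x]^{1/2}\;T_m\langle u;x,r,\Gamma\rangle.\tag{5.2}$$

*Proof.* Let $x\in\mathcal B(H')$, $X_1\in\mathcal U\cap\mathfrak h'_{x,-r}$ and $t\in\{s,r\}$. Lemma 4.1(a), and Lemma 4.1(b) with $b=r$, give
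$$(i\mu')(X_1+\mathfrak h'_{x,0}+\mathfrak h^\perp_{x,t-r})=|D_{H/H'}(\Gamma)|^{1/2}\operatorname{vol}(\mathfrak h^\perp_{x,t})\;\mu'(X_1+\mathfrak h'_{x,0}).\tag{5.3}$$

(a) Suppose that $\widehat{\mu'}$ vanishes on $\mathfrak h'_{0+}$. Then $\mu'$ gives mass zero to every coset of every $\mathfrak h'_{x,0}$. We apply Theorem 5.1 to $\widehat{i\mu'}\circ\lambda$, with $c=r$.

By (5.1), a sample vanishes if its coset misses $\mathcal V$. This covers the non-degenerate samples of depth greater than $r$. For the remaining samples of depth $r$, we may conjugate and assume that $X\in\mathcal U$. By Lemma 4.1(c), each coset of $\mathfrak h_{x,0}$ in $X+\mathfrak h_{x,(-r)+}$ is conjugate to one as in (5.3) with $t=r$, and so has mass zero. The integrand of (5.1) is constant on such cosets, so the sample vanishes.

(b) Write $T=\hat\mu\circ\lambda$ and $\mu|_{\mathcal V_m}=i\mu_m$, and let $\nu$ be the restriction of $\mu$ to the complement of $\bigcup\mathcal V_m$. Consider a sample of $\hat\nu\circ\lambda$ that has depth $r$, or is non-degenerate of greater depth. By Lemma 4.1(a, c), its coset either lies in $\bigcup\mathcal V_m$ or misses it. In the first case the sample vanishes by (5.1). In the second it equals the corresponding sample of $T$, which vanishes by hypothesis. Theorem 5.1 gives $\hat\nu\circ\lambda=0$, which is the first assertion.

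By (5.1), the left side of (5.2) is an integral over $\Gamma+\mathfrak h'_{x,(-r)+}+\mathfrak h^\perp_{x,-s}\subseteq\mathcal V_m$. Cut this into sets as in (5.3) with $t=s$. The integrand is constant on each, because $\lambda(u)\in\mathfrak h'_{x,0+}$. This gives (5.2) with the constant $|D_{H/H'}(\Gamma)|^{1/2}\operatorname{vol}(\mathfrak h^\perp_{x,s})$. Now $\operatorname{ad}\Gamma$ carries $\mathfrak h^\perp_{x,s}$ onto the dual of $\mathfrak h^\perp_{x,s+}$, so
$$|D_{H/H'}(\Gamma)|\operatorname{vol}(\mathfrak h^\perp_{x,s})\operatorname{vol}(\mathfrak h^\perp_{x,s+})=1.$$
The constant is therefore $[Q_x:L_x]^{1/2}$. ∎

Let $\xi\in\mathcal U$. Its centralisers in $H$ and $H'$ coincide, and we give them the same measure. If the orbital integral $\mu^{H'}_\xi$ converges, then so does $\mu^H_\xi$, and by definition
$$I_\Gamma(\hat\mu^{H'}_\xi\circ\lambda)=|D_{H/H'}(\Gamma)|^{1/2}\,\hat\mu^H_\xi\circ\lambda.\tag{5.4}$$

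## 6. Representations

### 6.1. Notation

Throughout §§6 and 7, we fix a *datum* consisting of

- twisted Levi subgroups $\mathbf G^0\subseteq\dots\subseteq\mathbf G^\ell=\mathbf G$;
- real numbers $0<r_0<\dots<r_{\ell-1}$;
- for $j<\ell$, elements $\Gamma^j\in\mathfrak g^{j+1}$, generic of depth $-r_j$, with centraliser $\mathbf G^j$ in $\mathbf G^{j+1}$;
- for $j<\ell$, characters $\phi_j$ of $G^j$ that equal $\psi_{\Gamma^j}$ on $G^j_{x,r_j}$ for all $x\in\mathcal B(G^j)$.

By (F2) and (F4), this is the positive-depth part of a generic Yu datum, with no requirement that $\mathbf G^0$ be elliptic. We omit Yu's last character $\phi_\ell$, which only twists everything by a character of $G$. Put $r_\ell=\infty$. Let $\phi^{(j)}$ be the character $\phi_j\cdots\phi_{\ell-1}$ of $G^j$, and put $\phi=\phi^{(0)}$.

Write $Q^j_x$, $L^j_x$, $M^j_x$, $\mathcal U^j$, $\mathcal V^j$ for the objects attached to $(\mathbf G^j,\mathbf G^{j+1},\Gamma^j)$.

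Let $(\pi,V)$ be an admissible complex representation of $G$. For $y\in\mathcal B(G^j)$, let $V^j_y$ be the subspace on which $L^i_y$ acts by $\psi_{\Gamma^i}\phi^{(i+1)}$ for all $j\le i<\ell$. The corresponding idempotents commute, and their product $P^j_y$ projects onto $V^j_y$.

On $V^j_y$, we let $G^j_y$ act by $\pi\otimes(\phi^{(j)})^{-1}$, and $Q^i_y$, for $i\ge j$, act by $\pi\otimes(\phi^{(i+1)})^{-1}$. This makes sense because, by (2.1), $Q^i_y$ preserves $V^i_y$ and commutes there with $G^i_{y,0+}$. For $j<\ell$, the group $G^j_{y,r_j}$ acts trivially on $V^j_y$. For $x\in\mathcal B(G^0)$, put $V^+_x=(V^0_x)^{G^0_{x,0+}}$.

### 6.2. Intertwining

**Lemma 6.1.** *Suppose that $\pi$ is generated by subspaces $\mathcal W_x\subseteq V_x^+$, for $x\in\mathcal B(G^0)$, that are stable under all $Q^i_x$. Let $y\in\mathcal B(G^j)$.*

(a) *$V^j_y$ is the sum of the spaces $\pi(k)P^j_y\pi(g)\mathcal W_x$, where $k\in Q^j_y\cdots Q^{\ell-1}_y$, $g\in G^j$ and $x\in\mathcal B(G^0)$.*

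(b) *Suppose that $a>0$, $X\in\mathfrak g^j_{y,-a}$, and $V^j_y$ contains the character $\psi_X$ of $G^j_{y,a}$. Then $X+\mathfrak g^j_{y,(-a)+}$ meets $\mathcal V^{j-1}$ if $j>0$, and is degenerate if $j=0$.*

*Proof.* (a) For $j=\ell$ this is the hypothesis. Assume it for $j+1$, and apply the idempotent attached to $L^j_y$, which commutes on $V^{j+1}_y$ with the $Q^i_y$ for $i>j$. We obtain the required sum, but with $g\in G^{j+1}$.

If a term is non-zero, then (3.2) shows that $\Gamma^j+(\mathfrak l^j_y)^\bullet$ meets $\operatorname{Ad}(g)(\Gamma^j+(\mathfrak l^j_x)^\bullet)$. By Lemma 4.1(b), $\Gamma^j+(\mathfrak l^j_x)^\bullet\subseteq\operatorname{Ad}(Q^j_x)\mathcal U^j$, and likewise for $y$. So Lemma 4.1(a) gives $g\in Q^j_yG^jQ^j_x$. The group $Q^j_y$ commutes with $P^j_y$, and $Q^j_x$ preserves $\mathcal W_x$, so (a) follows.

(b) By (a), the projector for the character $\psi_X\phi^{(j)}$ of $G^j_{y,a}$ is non-zero on some $\pi(g)\mathcal W_x$ with $g\in G^j$. If $j>0$, then $\pi(G^j_{x,r_{j-1}})$ acts on $\mathcal W_x$ by $\psi_{\Gamma^{j-1}}\phi^{(j)}$. By (3.2), the coset of $X$ meets $\operatorname{Ad}(g)(\Gamma^{j-1}+\mathfrak g^j_{x,(-r_{j-1})+})$, which lies in $\mathcal V^{j-1}$. If $j=0$, then $\pi(G^0_{x,0+})$ acts by $\phi$, and the coset meets $\operatorname{Ad}(g)\mathfrak g^0_{x,0}$. ∎

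### 6.3. Twisted Weil representations and matching

For $x\in\mathcal B(G^j)$, the quotient $\mathsf V^j_x=Q^j_x/L^j_x$ is a symplectic $\mathbb F_p$-space. Yu attaches to it a Heisenberg–Weil representation of $G^j_x\ltimes Q^j_x$, on which $L^j_x$ acts by $\psi_{\Gamma^j}$ and $G^j_{x,0+}$ acts trivially [Yu, §11]. Let $\omega^j_x$ be its twist by the sign character $\epsilon_x=\epsilon_x^{G^{j+1}/G^j}$ of [FKS]. For $x\in\mathcal B(G^0)$, put $\omega_x=\bigotimes_j\omega^j_x$, a representation of $G^0_x\ltimes\prod_jQ^j_x$.

**Definition 6.2.** An admissible representation $\sigma$ of $G^0$ *matches* $\pi$ if

- $\pi$ is generated by the spaces $V^+_x$, and $\sigma$ by the spaces $\sigma^{G^0_{x,0+}}$, for $x\in\mathcal B(G^0)$; and
- $V^+_x\cong\omega_x\otimes\sigma^{G^0_{x,0+}}$ as representations of $G^0_x\ltimes\prod_jQ^j_x$, for every such $x$.

Restoring the twists by the $\phi^{(i)}$ turns $\omega_x$ into the usual twisted Heisenberg–Weil representation $\kappa_x$ of $K_x=G^0_xQ^0_x\cdots Q^{\ell-1}_x$. The second condition then says that $V_x^+\cong\kappa_x\otimes\sigma^{G^0_{x,0+}}$ under $\pi(K_x)$.

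**Lemma 6.3.**

(a) *For $y$ near $x$ in $\mathcal B(G^0)$, the space of $\prod_jM^j_y$-fixed vectors in $\omega_x$ is isomorphic to $\omega_y$ as a representation of $G^0_y$.*

(b) *Let $\gamma\in G^0$ be bounded, and suppose that conjugation by $\gamma$ on $\mathbf G$ has finite order prime to $p$. There is a sign $\mathfrak G(\gamma)$ such that, for all $\gamma$-fixed $x\in\mathcal B(G^0)$,*
$$\operatorname{tr}\omega_x(\gamma)=\mathfrak G(\gamma)\prod_j|(\mathsf V^j_x)^\gamma|^{1/2}.$$

(c) *If $\sigma$ matches $\pi$, then there is $\varepsilon\in(0,r_0)$ such that $(V^0_y)^{G^0_{y,\varepsilon}}\cong\omega_y\otimes\sigma^{G^0_{y,\varepsilon}}$ as representations of $G^0_y$, for all $y\in\mathcal B(G^0)$.*

*Proof.* For (a) and (b), we treat one index $j$ at a time and suppress it.

(a) We have $M_x\subseteq M_y\subseteq Q_y\subseteq Q_x$. The image $\mathsf U$ of $M_y$ in $\mathsf V_x$ is isotropic, and $\mathsf U^\perp/\mathsf U=\mathsf V_y$. Yu's map $Q_x\to\mathsf V_x\times\mathbb F_p$ is the restriction of one over a splitting field that sends elements of root groups outside $\mathbf G^j$ to elements $(v,0)$. Using a torus whose apartment contains $x$ and $y$, we see that it sends $M_y$ onto $\mathsf U\times0$.

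The $(\mathsf U\times0)$-fixed space in the Weil representation of $\mathsf V_x$ is the Weil representation of $\mathsf U^\perp/\mathsf U$, twisted by the quadratic character $\delta$ of $\det(\,\cdot\mid\mathsf U)$. This is [Gé, Theorem 2.4(b)], with the correction explained in [S2, §1.1].

By [FKS, Lemma 4.1.2], $\epsilon_x\delta^x_y=\epsilon_y\delta^y_x$. Here $\delta^x_y$ is the quadratic character of the determinant on the image of $Q_x\cap L_y$ in $\mathsf V_x$. In our situation $\delta^x_y=\delta$ and $\delta^y_x=1$, which proves (a).

(b) The trace at $x$ is $\pm|\mathsf V_x^\gamma|^{1/2}$ [Gé, Corollary 4.8.1]. For $y$ near $x$, both fixed by $\gamma$, part (a) gives
$$\operatorname{tr}\omega_y(\gamma)=\operatorname{Av}_{v\in\mathsf U}\operatorname{tr}\omega_x(\gamma v)=\operatorname{Av}_{v\in\mathsf U^\gamma}\operatorname{tr}\omega_x(\gamma v).$$
The second equality holds because conjugation by $\mathsf U$ removes the component of $v$ in $(\gamma-1)\mathsf U$. The space $\mathsf V_x^\gamma$ is non-degenerate, so conjugation by it shows that the terms with $v\ne0$ vanish. The sign is thus locally constant on the convex set of fixed points, hence constant.

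(c) Recall that $L^j_y=G^j_{y,r_j}M^j_y$, and note that $G^j_{y,r_j}\subseteq M^{j-1}_y$ for $j>0$. So, for $\varepsilon<r_0$, the space $(V^0_y)^{G^0_{y,\varepsilon}}$ consists of the vectors of $V$ on which $\pi(G^0_{y,\varepsilon})$ acts by $\phi$ and each $\pi(M^j_y)$ acts by $\phi^{(j+1)}$.

For $y$ near $x$ and $\varepsilon$ small, (F5) therefore identifies it with the subspace of $V^+_x$ fixed by $G^0_{y,\varepsilon}$ and all $M^j_y$. By (a), this is $\omega_y\otimes\sigma^{G^0_{y,\varepsilon}}$. Cocompactness makes $\varepsilon$ uniform. ∎

The sign $\mathfrak G(\gamma)$ is the product over $j$ of the twisted Gauss sums $\widetilde{\mathfrak G}_{G^{j+1}/G^j}(\Gamma^j,\gamma)$ of [S2, §8.2].

We use the following theorem of Dat and Fintzen [DF, Introduction, Main result (Take 2), (ii) and (iii)], stated for complex coefficients and enlarged buildings.

> The category of smooth representations of $G$ is a product of subcategories. Each of them, after a twist by a character of $G$, comes with a datum and an equivalence $\mathcal I$ to it from the depth-0 category of $G^0$. For all $x\in\mathcal B(G^0)$ and all representations $\rho$ of $G^0_x/G^0_{x,0+}$, we have $\mathcal I(\operatorname{ind}_{G^0_x}^{G^0}\rho)\cong\operatorname{ind}_{K_x}^G(\kappa_x\otimes\rho)$.

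**Proposition 6.4.**

(a) *For the enlarged building, every depth-0 representation $\sigma$ of finite length matches $\mathcal I(\sigma)$.*

(b) *Let $\pi=\operatorname{ind}_{K_o}^G(\kappa_o\otimes\rho)$ be a supercuspidal representation given by the twisted Yu construction. For the reduced building, $\sigma=\operatorname{ind}_{G^0_o}^{G^0}\rho$ matches $\pi$.*

*Proof.* (a) The representation $\pi=\mathcal I(\sigma)$ has finite length, so is admissible. It is a quotient of a sum of representations $\operatorname{ind}_{K_x}^G(\kappa_x\otimes\rho)$, so the $V_x^+$ generate it. By the Stone–von Neumann theorem, $V^+_x\cong\kappa_x\otimes\sigma_x$ for some representation $\sigma_x$ of the finite group $G^0_x/G^0_{x,0+}$. Frobenius reciprocity and the equivalence give
$$\operatorname{Hom}(\rho,\sigma_x)\cong\operatorname{Hom}_{K_x}(\kappa_x\otimes\rho,\pi)\cong\operatorname{Hom}_{G^0_x}(\rho,\sigma)$$
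for all $\rho$. Hence $\sigma_x\cong\sigma^{G^0_{x,0+}}$.

(b) We argue as in [F2]. The subspace $\mathcal W=\omega_o\otimes\rho$ of $V^+_o$ generates $\pi$. Let $z\ne o$ in $\mathcal B(G^0)$, and take $y\in(o,z]$ near $o$. Then
$$M^j_y=(M^j_z\cap Q^j_o)M^j_o\qquad\text{and}\qquad G^0_{y,0+}=(G^0_{z,0+}\cap G^0_{o,0})G^0_{o,0+}.$$
By Lemma 6.3(a), the vectors of $\mathcal W$ fixed by these groups form $\omega_y\otimes\rho^{G^0_{y,0+}}$. This is zero, because $o$ is a vertex and $\rho$ is cuspidal. So the projector onto $V_z^+$ kills $\mathcal W$.

Lemma 6.1(a) now shows that $V^+_o=\mathcal W$, and that $V^+_x=0$ for $x\notin G^0o$. The case $\ell=0$ gives the corresponding statements for $\sigma$. ∎

## 7. Descending the tower

### 7.1. Centring at an absolutely semisimple element

Throughout §7, let $\gamma\in G$ be a bounded element such that conjugation by $\gamma$ has finite order prime to $p$. Put $\mathbf J=C_{\mathbf G}(\gamma)^\circ$. Then $\mathcal B(J)$ is the fixed-point set of $\gamma$ [KP, Theorem 12.7.1]. For $x\in\mathcal B(J)$ and $a>0$, Lemma 3.4 shows that the centraliser of $\gamma$ in $G_{x,a}$ is $J_{x,a}$.

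Every bounded element has the form $\gamma u$, with $\gamma$ as above and $u\in J_{0+}$. Indeed, the topological Jordan decomposition [S0] and (F6) give such a commuting product with $u\in G_{0+}$. (For the reduced building, decompose in $G_{\rm ad}$ and lift along the bijection $(G_{\rm der})_{0+}\to(G_{\rm ad})_{0+}$.) The convex set $\{x:u\in G_{x,0+}\}$ is $\gamma$-stable, and contains a fixed point as in Lemma 4.2.

**Lemma 7.1.** *Let $x\in\mathcal B(J)$ and $u\in J_{x,0+}$. Let $\theta$ be a character of an open subgroup $K\subseteq G_{x,0+}$, with $(K,\theta)$ normalised by $\gamma$ and $u$. For every finite-dimensional smooth representation $\tau$ of $G_x$,*
$$\operatorname{Av}_{k\in K\cap J}\operatorname{tr}\tau(\gamma uk)\,\theta(k)^{-1}=\operatorname{tr}(\gamma u\mid\tau^{(K,\theta)}).$$

*Proof.* The right side is the same mean taken over all of $K$, and the integrand is invariant under $K$-conjugation of $\gamma uk$. Work in the finite group $\langle\bar\gamma\rangle\ltimes G_{x,0+}/G_{x,n}$, where $\bar\gamma$ is conjugation by $\gamma$ and $n$ is large. By coprimality, $K\cap J$ maps onto $\bar K^{\bar\gamma}$.

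Every element of $\bar\gamma\bar u\bar K^{\bar\gamma}$ has prime-to-$p$ part $\bar\gamma$. So the conjugation map $\bar K\times^{\bar K^{\bar\gamma}}\bar\gamma\bar u\bar K^{\bar\gamma}\to\bar\gamma\bar u\bar K$ is injective. It is bijective by counting, so the two means agree. ∎

Consequently there is a unique $\Theta_{\pi,\gamma}\in\mathcal D(J)$ with
$$\operatorname{Av}_{k\in K\cap J}\Theta_{\pi,\gamma}(uk)=\operatorname{tr}(\gamma u\mid V^K)$$
for all $x$, $u$, $K$ as in the lemma. Indeed, the lemma makes these conditions consistent on each $J_{x,0+}$. Taking $K=G_{x,n}\cap G_{y,n}$ shows that they agree on overlaps. Wherever the character $\Theta_\pi$ is locally constant, in particular on the regular semisimple set, $\Theta_{\pi,\gamma}$ is the function $u\mapsto\Theta_\pi(\gamma u)$.

### 7.2. Characters

For $g\in G$, conjugate the datum to obtain $\mathbf G^j_g=g^{-1}\mathbf G^jg$, $\Gamma^j_g$, $\phi_j^g$, $\sigma^g$ and $\mathfrak G_g$. If $\gamma\in G^j_g$, put $\mathbf J^j_g=\mathbf J\cap\mathbf G^j_g$. For $j<\ell$, the element $\Gamma^j_g$ is then generic in $\mathfrak j^{j+1}_g$, with centraliser $\mathbf J^j_g$. In particular $\mathbf J^j_g$ is connected, and Proposition 5.2(a) gives an operator
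$$I^j_g:\mathcal D(J^j_g)\to\mathcal D(J^{j+1}_g).$$

Only finitely many double cosets $G^jgJ$ satisfy $\gamma\in G^j_g$. This follows from (F1), since $\mathbf G^j_g$ then contains a maximal torus of $\mathbf J$, and a given torus lies in $\mathbf G^j_g$ for at most $|W|$ cosets $G^jg$.

**Theorem 7.2.** *Suppose that $\sigma$ matches $\pi$. Then, on all of $J_{0+}$,*
$$\Theta_{\pi,\gamma}=\sum_{\substack{g\in G^0\backslash G/J\\ \gamma\in G^0_g}}\mathfrak G_g(\gamma)\,\phi^g(\gamma)\;\bigl(I^{\ell-1}_g\circ\phi^g_{\ell-1}\circ\dots\circ I^0_g\circ\phi^g_0\bigr)(\Theta_{\sigma^g,\gamma}),$$
*where each $\phi^g_j$ in the composite acts by multiplication.*

*Proof.* Suppose that $\gamma\in G^j$. For $y\in\mathcal B(J^j)$, put
$$n^j_y=\prod_{j\le i<\ell}[Q^i_y\cap J:L^i_y\cap J]^{1/2}=\prod_{j\le i<\ell}|(\mathsf V^i_y)^\gamma|^{1/2}.$$
Call $T\in\mathcal D(J^j)$ a *$j$th reduction* if it has the following two properties.

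- **(R1)** Its non-degenerate samples of depth at least $r_j$ vanish.
- **(R2)** For $y\in\mathcal B(J^j)$, $u\in J^j_{y,0+}$ and real $0<a\le r_j$, we have $n^j_y\,T\langle u;y,a,0\rangle=\operatorname{tr}\bigl(\gamma u\mid(V^j_y)^{G^j_{y,a}}\bigr)$.

We use the same term for conjugate data. By Lemma 7.1 for $\mathbf G^j$, the equality in (R2) for one value of $a$ implies
$$n^j_y\operatorname{Av}_{k\in K\cap J}T(uk)\theta(k)^{-1}=\operatorname{tr}\bigl(\gamma u\mid(V^j_y)^{(K,\theta)}\bigr)\tag{7.1}$$
whenever $G^j_{y,a}\subseteq\ker\theta\subseteq K\subseteq G^j_{y,0+}$ and $(K,\theta)$ is normalised by $\gamma$ and $u$. In particular, it implies (R2) for smaller $a$. Since $r_\ell=\infty$, the element $\Theta_{\pi,\gamma}$ is an $\ell$th reduction.

*Step 1. If $T$ is a $(j+1)$st reduction, then*
$$T=\sum_{\substack{h\in G^j\backslash G^{j+1}/J^{j+1}\\ \gamma\in G^j_h}}\phi_j^h(\gamma)\,I^j_h(\phi^h_j\,T'_h),$$
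*where $T'_h$ is a $j$th reduction for the datum conjugated by $h$.*

Put $r=r_j$ and $\mathbf H=\mathbf J^{j+1}$. Suppose that $T\langle u;y,a,X\rangle\ne0$ with $r\le a<r_{j+1}$. By (7.1), $V^{j+1}_y$ contains the character $\psi_X$ of $G^{j+1}_{y,a}$. By Lemma 6.1(b), $X+\mathfrak g^{j+1}_{y,(-a)+}$ meets $\mathcal V^j$, whose elements have depth $-r$.

If $a>r$, the coset is therefore degenerate, and $d(X)>-a$. Together with (R1), this shows that all non-degenerate samples of depth greater than $r$ vanish.

If $a=r$, then Lemma 4.1(c) gives $X\in\operatorname{Ad}(h)^{-1}\mathcal U^j$ for some $h\in G^{j+1}$. Since $\gamma$ fixes $X$, Lemma 4.1(a) gives $\gamma\in G^j_h$. So $X$ lies in
$$\mathcal U_h:=\mathfrak h\cap\operatorname{Ad}(h)^{-1}\mathcal U^j=\Gamma^j_h+(\mathfrak j^j_h)_{(-r)+}.$$
By Lemma 4.1(a) again, the sets $\operatorname{Ad}(H)\mathcal U_h$ for distinct double cosets are disjoint.

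Proposition 5.2(b) now gives $T=\sum_hI^j_hT_h$, where $T_h=\hat\mu_h\circ\lambda$ with $\mu_h$ supported on $\mathcal U_h$. Put $T'_h(u)=\phi^h_j(\gamma u)^{-1}T_h(u)$. To check (R1) and (R2), we may conjugate the datum and assume that $h=1$.

For $a\ge r$, the sample $T'_1\langle u;y,a,X\rangle$ is a multiple of $T_1\langle u;y,a,\Gamma^j+X\rangle$. If $d(X)=-a$, then $\Gamma^j+X+\mathfrak j^j_{y,(-a)+}$ misses $\mathcal U_1$, so the sample vanishes by (5.1). This is (R1).

For (R2), apply (7.1) to $T$ with $(K,\theta)=(L^j_y,\psi_{\Gamma^j})$, and then use (5.2). We obtain
$$\phi_j(\gamma u)\operatorname{tr}(\gamma u\mid V^j_y)=n^j_y\,T_1\langle u;y,r,\Gamma^j\rangle=n^j_y\,\phi_j(\gamma u)\,T'_1\langle u;y,r,0\rangle.$$
This is (R2) for $a=r_j$, and hence for all $a$.

*Step 2. If $T$ is a $0$th reduction, then $T=\mathfrak G(\gamma)\Theta_{\sigma,\gamma}$.*

All non-degenerate samples of $T$ vanish. For depth at least $r_0$ this is (R1), and for smaller depth it follows from (7.1) and Lemma 6.1(b). The same holds for $\Theta_{\sigma,\gamma}$, by the same argument for $\sigma$ and the datum of length $0$.

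Take $\varepsilon$ as in Lemma 6.3(c). An element $u\in J^0_{y,0+}$ acts trivially on $\omega_y$. So (R2) and Lemma 6.3(b, c) give
$$T\langle u;y,\varepsilon,0\rangle=\frac{\operatorname{tr}\omega_y(\gamma)}{n^0_y}\operatorname{tr}\bigl(\gamma u\mid\sigma^{G^0_{y,\varepsilon}}\bigr)=\mathfrak G(\gamma)\,\Theta_{\sigma,\gamma}\langle u;y,\varepsilon,0\rangle.$$
Apply Theorem 5.1 to the difference, with $c=\varepsilon$.

*Step 3.* Apply Step 1 to $\Theta_{\pi,\gamma}$, then to each resulting reduction, and so on, and finish with Step 2. For $g$ with $\gamma\in G^{j+1}_g$, the map $h\mapsto gh$ is a bijection from $G^j_g\backslash G^{j+1}_g/J^{j+1}_g$ to $G^j\backslash G^{j+1}gJ/J$. Conjugation by $h$ does not change the part of the datum with index greater than $j$. So the iterated sums combine into the stated sum. ∎

**Corollary 7.3.** *Let $\pi$ be any irreducible smooth representation of $G$. After twisting $\pi$ by a character of $G$, there are a datum and an irreducible depth-0 representation $\sigma$ of $G^0$ for which Theorem 7.2 computes $\Theta_\pi$ at every compact, regular semisimple element. If $\pi$ is given by the twisted Yu construction, then the theorem, applied to its Yu datum, computes $\Theta_\pi$ at every regular semisimple element that is compact modulo the centre.*

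*Proof.* Combine the theorem with Proposition 6.4 and the decomposition of bounded elements in §7.1. ∎

Put $\Gamma_g=\sum_j\Gamma^j_g$.

**Corollary 7.4.** *Suppose that $\sigma$ matches $\pi$. For each $g$ in Theorem 7.2, suppose that $\phi^g_j=\psi_{\Gamma^j_g}$ on $(J^j_g)_{0+}$ for all $j$, and that*
$$\Theta_{\sigma^g,\gamma}=\sum_{\mathcal O}c_{\mathcal O}(\sigma^g,\gamma)\,\hat\mu^{J^0_g}_{\mathcal O}\circ\lambda,$$
*a finite sum over orbits of depth greater than $-r_0$ (for example, nilpotent orbits) whose orbital integrals converge. Then*
$$\Theta_{\pi,\gamma}=\sum_{\substack{g\in G^0\backslash G/J\\ \gamma\in G^0_g}}\mathfrak G_g(\gamma)\,\phi^g(\gamma)\,|D_{J/J^0_g}(\Gamma_g)|^{1/2}\sum_{\mathcal O}c_{\mathcal O}(\sigma^g,\gamma)\,\hat\mu^J_{\Gamma_g+\mathcal O}\circ\lambda.$$

*Proof.* Suppress $g$. If $\xi\in\mathfrak j^j$ has depth greater than $-r_j$, then multiplication by $\phi_j$ carries $\hat\mu_\xi\circ\lambda$ to $\hat\mu_{\Gamma^j+\xi}\circ\lambda$, and (5.4) applies to the result. The element $\Gamma^j+\xi$ has depth $-r_j>-r_{j+1}$, so we can iterate. Finally, $\prod_j|D_{J^{j+1}/J^j}(\Gamma^j)|=|D_{J/J^0}(\Gamma)|$. ∎

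For supercuspidal $\pi$, this is the formula of [S2, §10.2] with $R_{-1}=0+$, written for un-normalised characters.

If $F$ has characteristic 0 and $p$ is large, then the hypotheses can be met for every irreducible $\pi$. Take $\lambda=\log$, as in Remark 3.3. Choose the $\Gamma^j$ as in [FKS, proof of Lemma 4.3.3], and expand the depth-0 character by [D, AK]. At $\gamma=1$ we obtain
$$\Theta_\pi(\exp Y)=|D_{G/G^0}(\Gamma)|^{1/2}\sum_{\mathcal O}c_{\mathcal O}(\sigma,1)\,\hat\mu^G_{\Gamma+\mathcal O}(Y)\qquad(Y\in\mathfrak g_{0+}).$$
So, up to one explicit constant, the Harish-Chandra–Howe coefficients of $\sigma$ are Kim–Murnaghan coefficients for $\pi$.

**Example 7.5.** Theorem 7.2 remains explicit when $\phi$ is not of the form $\psi_\Gamma$. Let $\ell=1$, let $\mathbf G^0=\mathbf S$ be a torus, and let $\sigma$ be a character matching $\pi$. By (L2), there is a finite Fourier expansion $\phi=\sum_\xi a_\xi\psi_\xi$ on $S_{0+}$, with $\xi$ ranging over $(\Gamma^0+\mathfrak s_{(-r_0)+})/\mathfrak s_0$. Put $\xi_g=\operatorname{Ad}(g)^{-1}\xi$. By (5.4),
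$$\Theta_\pi(\gamma u)=\sum_{\substack{g\in S\backslash G/J\\ \gamma\in S_g}}\mathfrak G_g(\gamma)\,(\sigma\phi)^g(\gamma)\,|D_{J/S_g}(\Gamma_g)|^{1/2}\sum_\xi a_\xi\,\hat\mu^J_{\xi_g}(\lambda(u)).$$
If $F$ has characteristic $p$ and $\phi$ has order $p^2$ on $S_{0+}$, then no mock exponential satisfies the representability hypothesis of [S2] on $\mathfrak s_{0+}$, but this formula holds.
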